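\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exam}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Es}{\mathsf{E}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Isolated singularities that lie only on varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 2$, we show that any projective $n$-fold containing a general ordinary hypersurface point of large multiplicity $m$ is of general type, and that the least canonical volume of such a variety has order $m^{n+1}$. In dimension two, we also give rational singularities that lie only on surfaces of general type.
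\end{abstract}

\section*{Introduction}

A \emph{model} of an isolated complex singularity is a projective variety with a point at which it is analytically isomorphic to that singularity. Models always exist \cite{Art69}, and they are far from unique, since any finite cover which is \'etale over the point gives a new one. In this paper we ask how simple the birational type of a model can be. The question goes back to Enriques, who asked whether any given surface singularity can be found on a rational surface. Bogomolov, Cascini and de Oliveira proved that every isolated singularity has a simply connected model with no other singular points. Their models are of general type, and they stated the expectation that, for some singularities, this cannot be avoided (\cite{BCO}, Introduction). The main result of this paper confirms this expectation in every dimension $n\geq 2$.

Namely, fix any smooth hypersurface $\{f_m=0\}\subset\PP^n$ of degree $m$, where $m\geq n+4$ if $n\geq 14$, and $m\geq 250$ otherwise. We prove that, if the higher order terms of $f=f_m+f_{m+1}+\cdots$ lie in a suitable non-empty Zariski open set, then every model of the singularity $f=0$ is of general type (Theorem \ref{main}). Nothing is assumed about the other singularities of the model. Moreover, the canonical volume of every model is at least $\gamma_n m^{n+1}$, with $\gamma_n>0$ depending only on $n$, and this order of growth is optimal. In dimension two we give a second, explicit family of examples. They are rational singularities, and for them the resolution graph alone forces all the models to be of general type (Theorem \ref{rat}).

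The closest earlier work is that of Ciliberto and Greco \cite{CG}, who answered the question of Enriques in the negative. They showed that, given an algebraic family of surfaces, there are normal singularities that occur on no surface birational to a member of the family. This does not exclude all the surfaces which are not of general type, since these are not birationally bounded. The sets of rational double points that fit on a rational surface are studied in \cite{BCO}. Like \cite{CG}, we compare the number of parameters of the singularities with that of their models, but our models are not confined in advance to any family. We obtain the family from the singularity itself, by means of the injectivity theorem of Esnault--Viehweg and Ambro \cite{EV,Amb}. Its parameters are then bounded using the classical relation between moving hypersurfaces and adjoint forms (see \cite{Zar} for plane curves).

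The paper has five sections. Section 1 collects the facts we need about ordinary points and families of hypersurfaces. In Section 2 we construct canonical forms with prescribed poles along the exceptional divisor, and we use them to map any model onto a hypersurface. Section 3 contains the main step: if the canonical class of the model is small, this hypersurface is determined, up to finitely many choices, by a short jet of the map. The main theorem is derived in Section 4, and Section 5 deals with rational surface singularities.

\section{Preliminaries}

In this section we set the notation and prove three auxiliary lemmas. We work over $\CC$, and varieties are irreducible. A $\QQ$-divisor is \emph{$\QQ$-effective} if some positive multiple of it is linearly equivalent to an effective divisor. The \emph{volume} of a divisor $A$ on a projective $n$-fold is
\[
\vol(A)=\limsup_{a\to\infty} \frac{n!\,h^0(aA)}{a^n}.
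\]
It extends to $\QQ$-divisors, is homogeneous of degree $n$, and does not decrease when a $\QQ$-effective divisor is added (see \cite{Laz} 2.2.C). The \emph{canonical volume} of a projective variety is $\vol(K_Y)$, where $Y$ is any resolution. The variety is \emph{of general type} if this number is positive.

Until the end of Section 4, $n\geq 2$ and $m\geq n+4$ are integers, and we put
\[
e=m-n-1\geq 3,\qquad l=(n+1)m.
\]

\subsection{Ordinary points and their infinitesimal neighbourhoods}

Let $R=\CC\{x_0,\dots,x_n\}$, with maximal ideal $\m$, and write
\[
N(r)=\dim R/\m^r=\binom{r+n}{n+1}.
\]
A series $f\in R$ is an \emph{ordinary $m$-fold point} if it has order $m$ and its initial form $f_m$ defines a smooth hypersurface $E=E_f\subset \PP^n$. Blowing up the origin resolves the germ $V_f=\{f=0\}$. The exceptional divisor is $E$, and $\OO(-E)|_E=\OO_E(1)$. Since $n\geq 2$, the space $H^0(E,\OO_E(i))$ consists of the forms of degree $i$ modulo $f_m$. If $h(i)$ denotes its dimension, then for any fixed $u>0$ we have
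\begin{equation}\label{sumh}
\sum_{0\leq i\leq au}h(i)=m\,u^n\,\frac{a^n}{n!}+O(a^{n-1}).
\end{equation}
We denote by $rE_f$ the $r$-th multiple of the exceptional divisor, regarded as a projective subscheme of the blow-up of $\CC^{n+1}$.

\begin{lem}\label{nbhd}
Let $f$ be an ordinary $m$-fold point and let $r\geq 2$.
\begin{itemize}
\item[(a)] The scheme $rE_f$ depends only on $f$ modulo $\m^{m+r}$.
\item[(b)] For $i\geq 0$, the natural map $\m^i/\m^{i+r}\to H^0(rE_f,\OO(-iE))$ is onto. For $i=0$ it induces an isomorphism of algebras $R/((f)+\m^r)\cong H^0(rE_f,\OO)$.
\item[(c)] Let $C$ be a point or a smooth curve, let $\W\to C$ be smooth of relative dimension $n$, and let $\iota:rE_f\times C\to\W$ be a closed embedding over $C$. Near any point of the image there are analytic coordinates $z_1,\dots,z_{n-1},w$ which, together with a coordinate on $C$, form a coordinate system on $\W$, and such that the image has ideal $(w^r)$ and $\iota^*z_i$, $\iota^*w$ are pulled back from $rE_f$. In particular, the image is $r$ times the smooth divisor $\iota(E_f\times C)$.
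\end{itemize}
\end{lem}

\begin{proof}
In the chart $x_0=w$, $x_i=wy_i$ of the blow-up, $rE_f$ is defined by $w^r$ and $w^{-m}f$. This gives (a).

For (b), filter $H^0(rE_f,\OO(-iE))$ by the order of vanishing along $E$. For $0\leq a<r$, the $a$-th graded piece is a subspace of $H^0(E,\OO_E(i+a))$. Every element of the latter is the leading term of the section defined by a form of degree $i+a$, so the map is onto. For $i=0$, both algebras have dimension $\sum_{a<r}h(a)$.

For (c), write $rE_f$ locally as the space with ring $\CC\{z_1,\dots,z_{n-1},w\}/(w^r)$, and lift $z_i$ and $w$ to functions on $\W$. As $r\geq2$, the embedding $\iota$ induces an isomorphism of cotangent spaces. Hence the lifts, with a coordinate on $C$, are coordinates on $\W$, and the kernel of $\iota^*$ is $(w^r)$.
\end{proof}

\subsection{Jets and isomorphism classes}

The next lemma says that the singularity is determined by a jet, and that the jets defining the same singularity are few. Its proof includes, in our situation, the inequality $\mu\leq (n+1)\tau$ between the Milnor and Tjurina numbers, which is due to Liu \cite{Liu}.

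\begin{lem}\label{orbit}
Let $f$ be an ordinary $m$-fold point.
\begin{itemize}
\item[(a)] If $f'\equiv f$ modulo $\m^l$, then $V_{f'}\cong V_f$.
\item[(b)] The classes $g\in R/\m^l$ such that $R/((g)+\m^l)\cong R/((f)+\m^l)$ form a locally closed set of dimension at most
$N(l)-(m-1)^{n+1}/(n+1)$.
\end{itemize}
\end{lem}

\begin{proof}
The initial forms of the partial derivatives of $f$ are a regular sequence of forms of degree $m-1$. Therefore the Jacobian ideal $J\subset R$ has colength $(m-1)^{n+1}$ and contains $\m^{(n+1)(m-2)+1}$. In particular $\m^l\subset \m^2J$, and (a) is the finite determinacy theorem (\cite{GLS} Theorem I.2.23).

An isomorphism as in (b) lifts to an automorphism of $R/\m^l$, because $f\in\m^2$. So the set in (b) is the orbit of $f$ under the algebraic group $(R/\m^l)^\times\rtimes \mathrm{Aut}(R/\m^l)$. The tangent space to this orbit is the image of $(f)+\m J$. As $\m^l\subset J$, its codimension is at least $\tau=\dim R/((f)+J)$. Finally, $f^{n+1}\in\m^l\subset J$, so the powers of $f$ give a filtration of $R/J$ with $n+1$ graded pieces, each of which is a quotient of $R/((f)+J)$. Hence $(m-1)^{n+1}\leq (n+1)\tau$.
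\end{proof}

\subsection{Models and families of hypersurfaces}

Let $(X,p)$ be a model of $V_f$. Choose a projective resolution $Y\to X$ which, over a neighbourhood of $p$, is the blow-up of $p$. We call $(Y,E)$ a \emph{resolved model} of $f$, and we write $K=K_Y$. The subscheme $rE\subset Y$ is identified with $rE_f$; by GAGA, this identification is algebraic.

Let $\omega$ be the residue along $V_f$ of $dx_0\wedge\dots\wedge dx_n/f$. In the chart used above, this last form is $w^{n-m}\,dw\wedge dy_1\wedge\dots\wedge dy_n/(w^{-m}f)$. Thus, on an analytic neighbourhood of $E$ in $Y$, the divisor of $\omega$ is $-(e+1)E$, and $\omega$ gives isomorphisms
\begin{equation}\label{ident}
\OO(aK+bE)\cong\OO\bigl((b-a(e+1))E\bigr),\qquad
\OO(aK+bE)|_E\cong\OO_E\bigl(a(e+1)-b\bigr).
\end{equation}

We will need to resolve all the hypersurfaces of bounded degree at once. Whenever a variety is given with a morphism to $\PP^{n+1}$, the letter $L$ stands for the pull-back of the hyperplane class.

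\begin{lem}\label{family}
For any $d$, there are a reduced scheme $T$ of finite type, projective families $\W\to T$ and $\Z^{\nu}\to T$, and morphisms $\W\to\Z^\nu\to\PP^{n+1}\times T$ over $T$, such that:
\begin{itemize}
\item[(a)] for each $t\in T$, the map $\nu_t:Z^\nu_t\to\PP^{n+1}$ is the normalization of a hypersurface $Z_t$, and $t\mapsto Z_t$ is a bijection from $T$ onto the set of reduced irreducible hypersurfaces of degree at most $d$;
\item[(b)] $\W\to T$ is smooth, each $W_t\to Z_t^\nu$ is a resolution, and $\W\to\Z^\nu$ is an isomorphism over the union of the smooth loci of the $Z^\nu_t$.
\end{itemize}
\end{lem}

\begin{proof}
Let $T_0$ be an irreducible locally closed subset of the space of these hypersurfaces. Normalize the total space of the family over $T_0$, and resolve it by a projective morphism which is an isomorphism over the smooth locus. The generic fibres of the two families are geometrically normal and smooth, respectively. Hence, over a smooth dense open subset of $T_0$, both families are flat and their fibres are the normalizations and resolutions of the hypersurfaces. Over this subset, a smooth point of a fibre is a smooth point of the total space, which gives the last condition in (b). By Noetherian induction, $T$ can be taken to be a finite disjoint union of such subsets.
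\end{proof}

\section{Canonical forms with poles along the exceptional divisor}

In this section $(Y,E)$ is a resolved model of an ordinary $m$-fold point. We show that, whatever $Y$ is, the linear system $|K+3E|$ is large enough to recover a neighbourhood of $E$. The tool is the following case of the injectivity theorem (\cite{Amb} Theorem 2.3; see also \cite{EV} \S5 and \cite{Fuj} Theorem 1.4): \emph{if $E$ is a smooth divisor on a smooth projective variety $Y$, the natural map
\[
H^q(Y,K_Y+E)\longrightarrow H^q(Y,K_Y+bE)
\]
is injective for all $q\geq0$ and $b\geq 1$.} Notice that no positivity is required.

\begin{pro}\label{lift}
For every form $g$ of degree $i$, with $0\leq i\leq e-1$, there is a section $\eta_g\in H^0(Y,K+(e+1-i)E)$ whose restriction to $E$ is $g|_E$, under the identification \eqref{ident}.
\end{pro}

\begin{proof}
Put $b=e+1-i\geq2$. Near $E$, the form $g\omega$ is a section of $K+bE$. It defines a global section of the sheaf $\OO(K+bE)/\OO(K+E)$, which is supported on $E$. By the injectivity theorem with $q=1$, this section lifts to some $\eta_g\in H^0(Y,K+bE)$. The difference $\eta_g-g\omega$ has at most a simple pole along $E$. Since $b\geq2$, it vanishes on $E$ as a section of $K+bE$.
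\end{proof}

\begin{cor}\label{volume}
If $K-cE$ is $\QQ$-effective for some rational $c>0$, then
\[
\vol(K)\geq m\left(\frac{c\,(e-1)}{c+e+1}\right)^{n}>0 .
\]
\end{cor}

\begin{proof}
Let $A=K+(e+1)E$. A monomial of degree $i\leq a(e-1)$ is a product of $a$ monomials $g_1,\dots,g_a$ of degrees at most $e-1$. The product $\eta_{g_1}\cdots\eta_{g_a}$ is a section of $aA-iE$ which restricts on $E$ to that monomial. Hence $h^0(aA)\geq\sum_{i\leq a(e-1)}h(i)$, and \eqref{sumh} gives $\vol(A)\geq m(e-1)^n$. Now, if $\lambda=c/(c+e+1)$, then $K=\lambda A+(1-\lambda)(K-cE)$, and so $\vol(K)\geq\lambda^n\vol(A)$.
\end{proof}

From now on we write $D=K+3E$. By \eqref{ident}, $\OO(D)\cong\OO(-(e-2)E)$ near $E$.

\begin{pro}\label{hyp}
There are an irreducible hypersurface $Z\subset\PP^{n+1}$ of degree at most $\vol(D)$, with normalization $\nu:Z^\nu\to Z$, and a dominant rational map $\varphi:Y\dashrightarrow Z^\nu$ such that:
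\begin{itemize}
\item[(a)] $\nu\circ\varphi$ is given by $n+2$ sections of $D$ without common zeros on $E$;
\item[(b)] $\varphi$ is defined and \'etale near $E$, and it embeds every $rE$ as a closed subscheme of $Z^\nu$ contained in the smooth locus.
\end{itemize}
\end{pro}

\begin{proof}
Let $\varphi_0:Y\dashrightarrow\PP^s$ be the map defined by $|D|$. The sections $\eta_g$ with $\deg g=e-2$ belong to $H^0(D)$, and they cut on $E$ the complete system of $\OO_E(e-2)$, which is very ample because $e\geq3$. So $\varphi_0$ is a morphism near $E$, and it embeds $E$. Given $q\in E$, choose $g$ of degree $e-1$ with $g(q)\neq0$. Then $\eta_g\in H^0(D-E)$ is a section of $D$ whose divisor coincides with $E$ near $q$. It follows that $d\varphi_0$ is injective at $q$. It also follows that $h^0(D)\geq h(e-2)+1\geq n+2$.

Let $Z_0$ be the closure of the image of $\varphi_0$. It has dimension $n$. Its homogeneous coordinate ring is contained in $\bigoplus_a H^0(aD)$, so $\deg Z_0\leq\vol(D)$. A general linear projection to $\PP^{n+1}$, with centre disjoint from $Z_0$, maps $Z_0$ finitely and birationally onto a hypersurface $Z$ of the same degree. Thus $Z^\nu$ is also the normalization of $Z_0$, and $\varphi_0$ lifts to a map $\varphi$ satisfying (a).

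Near $E$, the morphism $\varphi$ is unramified, since $\varphi_0$ is. A dominant unramified morphism from a variety to a normal variety is \'etale (\cite{SGA} I.9.5). Hence $Z^\nu$ is smooth along $\varphi(E)$. Finally, $\varphi|_{rE}$ is proper, injective and unramified, so it is a closed embedding.
\end{proof}

When the canonical class of $Y$ is small, the hypersurface $Z$ satisfies two restrictions.

\begin{lem}\label{small}
Let $k\geq 3n+7$ be an integer and put $c=(k-3n-6)/(n+3)$. Assume that $K-cE$ is not $\QQ$-effective. Then, with the notation of \ref{hyp},
\begin{itemize}
\item[(a)] $\deg Z\leq m(e+1+c)^n$;
\item[(b)] if $W\to Z^\nu$ is a resolution which is an isomorphism over the smooth locus, and $E'=\varphi(E)\subset W$, then
$H^0(W,K_W+(n+2)L-kE')=0$.
\end{itemize}
\end{lem}

\begin{proof}
By the assumption, a non-zero section of $aD$ vanishes along $E$ to an order $i<a(3+c)$. Its leading term is a section of $\OO_E(a(e-2)+i)$. Hence $h^0(aD)\leq\sum_{i\leq a(e+1+c)}h(i)$, and (a) follows from \eqref{sumh}.

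For (b), take a birational morphism $\sigma:Y'\to Y$ from a smooth projective variety which is an isomorphism near $E$, and such that $\varphi$ induces a morphism $\varphi':Y'\to W$. This morphism is generically finite, and $\sigma^*D-\varphi'^*L$ is effective by \ref{hyp} (a). Pulling back forms, the space in (b) injects into
\[
H^0\bigl(Y',K_{Y'}+\sigma^*((n+2)D-kE)\bigr)=H^0\bigl(Y,K+(n+2)D-kE\bigr).
\]
The latter is zero, because $K+(n+2)D-kE=(n+3)(K-cE)$.
\end{proof}

\section{Singularities having a model with small canonical class}

Here we bound the dimension of the set of singularities to which \ref{small} applies. We begin by showing that a hypersurface satisfying condition (b) of that lemma cannot move if the $k$-th neighbourhood of $E$ stays fixed.

\begin{lem}\label{rigid}
Let $\W\to C$ be a smooth projective family of $n$-dimensional varieties over a smooth connected curve, and let $\Phi:\W\to\PP^{n+1}$ be a morphism mapping each fibre $W_t$ onto a hypersurface. Let $k\geq2$, let $\iota:kE_f\times C\to\W$ be a closed embedding over $C$, and write $E_t=\iota(E_f\times\{t\})$. Assume that
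\begin{itemize}
\item[(i)] $\Phi\circ\iota$ factors through the projection onto $kE_f$;
\item[(ii)] $H^0(W_t,K_{W_t}+(n+2)L-kE_t)=0$ for all $t\in C$.
\end{itemize}
Then $\Phi(W_t)$ does not depend on $t$.
\end{lem}

\begin{proof}
Since $\dim\W=n+1$, the Jacobian determinant of $\Phi$ is a section $\theta$ of $K_{\W}+(n+2)L$. Near a point of $\iota(E_f\times C)$, take coordinates $(z,w,t)$ as in \ref{nbhd} (c). By (i), the components of $\Phi$ in an affine chart have the form
\[
\Phi_i=u_i(z,w)+w^k\,v_i(z,w,t).
\]
All the derivatives $\partial\Phi_i/\partial t$ are then divisible by $w^k$, and hence so is $\theta$. As $K_\W|_{W_t}\cong K_{W_t}$, the restriction of $\theta$ to $W_t$ belongs to the space in (ii). Therefore $\theta=0$, and $\Phi$ is not dominant. The closure of $\Phi(\W)$ is thus an irreducible variety of dimension at most $n$, and it contains every hypersurface $\Phi(W_t)$.
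\end{proof}

Let $\F$ be the variety of the polynomials $f=f_m+f_{m+1}+\dots+f_{l-1}$ which are ordinary $m$-fold points. Fix an integer $k$ with $3n+7\leq k\leq nm$. The \emph{slice} through $f^0\in\F$ is
\[
\F(f^0)=\{f\in\F : f\equiv f^0 \bmod \m^{m+k}\}.
\]
It is an affine space of dimension $N(l)-N(m+k)$. By \ref{nbhd} (a), the scheme $kE_f$ is the same for all $f$ in a slice.

\begin{teo}\label{count}
Put $c=(k-3n-6)/(n+3)$, and assume that
\begin{equation}\label{ineq}
\frac{(m-1)^{n+1}}{n+1}>N(m+k)+(n+2)\bigl(N(e-2+k)-N(e-2)\bigr).
\end{equation}
Then there is a constructible set $B\subset\F$, whose intersection with each slice is not dense in that slice, such that $K-cE$ is $\QQ$-effective on every resolved model of every $f\in\F\setminus B$.
\end{teo}

\begin{proof}
Take the families of \ref{family} for $d=\lfloor m(e+1+c)^n\rfloor$, and put
\[
S=\bigl(\m^{e-2}/\m^{e-2+k}\bigr)^{\oplus(n+2)}.
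\]
An element $s\in S$ gives $n+2$ sections of $\OO(-(e-2)E)$ on $kE_f$. If these have no common zeros, they define a morphism $\psi_{f,s}:kE_f\to\PP^{n+1}$. Let $M$ be the set of all $(f,t,s,\iota)$, with $f\in\F$, $t\in T$, $s\in S$ and $\iota:lE_f\to Z^\nu_t$ a morphism, such that:
\begin{enumerate}
\item $\iota$ is a closed embedding with image in the smooth locus, so that it may also be viewed as an embedding into $W_t$;
\item $\psi_{f,s}$ is defined, and it equals the restriction of $\nu_t\circ\iota$ to $kE_f$;
\item $H^0(W_t,K_{W_t}+(n+2)L-k\,\iota(E_f))=0$.
\end{enumerate}

\textbf{Step 1.} \emph{$M$ is the set of points of a reduced scheme of finite type.} The schemes $lE_f$ form a flat projective family over $\F$, since their structure sheaves are successive extensions of the sheaves $\OO_{E_f}(i)$, $0\leq i<l$. So the triples $(f,t,\iota)$ are parametrized by a relative Hom scheme (\cite{Kol} I.1.10). Condition 2 implies that $\iota^*L$ restricts to $\OO_{E_f}(e-2)$. This fixes the Hilbert polynomial of the graph of $\iota$ with respect to the ample bundle $\OO(-E)\boxtimes\OO(L)$, and so only a part of finite type of the Hom scheme is involved. Condition 1 is open, condition 2 is locally closed, and condition 3 is open by semicontinuity.

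Let $B$ be the image of $M$ in $\F$. It is constructible.

\textbf{Step 2.} \emph{If $K-cE$ is not $\QQ$-effective on some resolved model of $f$, then $f\in B$.} Let $Z$ and $\varphi$ be given by \ref{hyp}. By \ref{small} (a), $Z=Z_t$ for some $t\in T$. The map $\iota=\varphi|_{lE}$ satisfies condition 1 by \ref{hyp} (b), and condition 3 by \ref{small} (b). By \ref{hyp} (a), the restriction of $\nu_t\circ\iota$ to $kE$ is given by $n+2$ sections of $\OO(D)|_{kE}\cong\OO(-(e-2)E)|_{kE}$. By \ref{nbhd} (b) these come from some $s\in S$, and condition 2 holds.

Now fix $f^0\in\F$, and let $M^0\subset M$ be the preimage of the slice $\F(f^0)$.

\textbf{Step 3.} \emph{The image of $M^0$ in $T$ has dimension at most $\dim S$.} It is enough to show that each fibre of $M^0\to S$ has finite image in $T$. If this fails for the fibre over $s$, there is a morphism from a smooth connected curve $C$ to that fibre such that the induced map $C\to T$ is not constant. Pull back $\W$ to $C$. Since $kE_f=kE_{f^0}$ all along $C$, the maps $\iota$ give a closed embedding $kE_{f^0}\times C\to\W\times_TC$ over $C$. By condition 2, its composition with the map to $\PP^{n+1}$ is the projection onto $kE_{f^0}$ followed by $\psi_{f^0,s}$. By condition 3 and \ref{rigid}, the hypersurface $Z_t$ is constant along $C$. This contradicts the injectivity of $t\mapsto Z_t$.

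\textbf{Step 4.} \emph{For fixed $t$, the set of those $f$ that occur in a point $(f,t,s,\iota)$ of $M$ has dimension at most $N(l)-(m-1)^{n+1}/(n+1)$.} For such a point, put $E'=\iota(E_f)\subset W_t$. By \ref{nbhd} (c), $\iota$ is an isomorphism from $lE_f$ onto $lE'$. In particular, the normal bundle of $E'$ is $\OO_{E_f}(-1)$, which has no sections. So $E'$ is an isolated point of the Hilbert scheme of $W_t$, and there are only countably many possibilities for it. By \ref{nbhd} (b), we have $R/((f)+\m^l)\cong H^0(lE',\OO)$. The constructible set under consideration is therefore contained in a countable union of sets as in \ref{orbit} (b). As $\CC$ is uncountable, the claim follows.

By Steps 3 and 4,
\[
\dim\bigl(B\cap\F(f^0)\bigr)\leq \dim S+N(l)-\frac{(m-1)^{n+1}}{n+1}.
\]
Since $\dim S=(n+2)(N(e-2+k)-N(e-2))$, inequality \eqref{ineq} says that the right-hand side is smaller than $N(l)-N(m+k)=\dim\F(f^0)$.
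\end{proof}

\section{Models of a general ordinary point}

It remains to decide when \eqref{ineq} holds. The smallest admissible value of $k$ will give models of general type, and a value proportional to $m$ will give the bound on the volume. Put
\[
m_0(n)=\begin{cases}250&\text{if } 2\leq n\leq13,\\ n+4&\text{if } n\geq14.\end{cases}
\]

\begin{lem}\label{numbers}
\begin{itemize}
\item[(a)] If $m\geq m_0(n)$, then \eqref{ineq} holds for $k=3n+7$.
\item[(b)] There is some $\delta\in(0,1)$, depending only on $n$, such that \eqref{ineq} holds for $k=\lfloor\delta m\rfloor$ and all large $m$.
\end{itemize}
\end{lem}

\begin{proof}
For $k=3n+7$, the inequality between the arithmetic and geometric means gives
\begin{gather*}
N(m+k)=\binom{m+4n+7}{n+1}\leq\frac{(m+\frac72n+7)^{n+1}}{(n+1)!},\\
N(e-2+k)-N(e-2)\leq k\binom{m+3n+3}{n}\leq(3n+7)\frac{(m+\frac52n+\frac72)^n}{n!}.
\end{gather*}
Multiplying \eqref{ineq} by $(n+1)!/(m-1)^{n+1}$, we see that it suffices to prove
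\begin{equation}\label{ineq2}
n!>\alpha^{n+1}+\frac{(n+1)(n+2)(3n+7)}{m-1}\,\beta^n,
\end{equation}
where
\[
\alpha=1+\frac{7n+16}{2(m-1)},\qquad \beta=1+\frac{5n+9}{2(m-1)}.
\]

If $n=2$, then $\alpha<1.07$ and $\beta<1.04$, and the right-hand side of \eqref{ineq2} is less than $1.23+0.68<2$.

If $3\leq n\leq 13$, then $\beta<\alpha<5/4$, and the right-hand side is less than
\[
(5/4)^{n+1}+\frac{(n+1)(n+2)(3n+7)}{249}\,(5/4)^n .
\]
This number is less than $5$ for $n=3$, and it is multiplied by less than $3$ when $n$ increases by one. So it is less than $n!$.

If $n\geq14$, then $m-1\geq n+3$. Hence $\alpha<9/2$ and $\beta<7/2$, and the right-hand side is less than
\[
(9/2)^{n+1}+(n+2)(3n+7)(7/2)^n .
\]
This number is less than $4\cdot10^{10}<14!$ for $n=14$, and it is multiplied by at most $9/2$ when $n$ increases by one. This proves (a).

For (b), take $k=\lfloor \delta m\rfloor$, multiply \eqref{ineq} by $(n+1)!/m^{n+1}$ and let $m\to\infty$. The two sides tend to $n!$ and to $(n+3)(1+\delta)^{n+1}-(n+2)$, respectively. The second limit is less than $2\leq n!$ if $\delta$ is small.
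\end{proof}

We can now prove the main result.

\begin{teo}\label{main}
For every $n\geq2$ there is a constant $\gamma_n>0$ with the following property. Let $m\geq m_0(n)$, and let $F$ be any form of degree $m$ defining a smooth hypersurface in $\PP^n$. In the affine space of the polynomials
\[
F+f_{m+1}+\dots+f_{(n+1)m-1}
\]
there is a non-empty Zariski open set $U$ such that, for every $f\in R$ congruent to an element of $U$ modulo $\m^{(n+1)m}$:
\begin{itemize}
\item[(a)] every model of $V_f$ is of general type, with canonical volume at least $\gamma_n\,m^{n+1}$;
\item[(b)] some model of $V_f$ has canonical volume at most $(n+1)^{n+1}m^{n+1}$.
\end{itemize}
\end{teo}

\begin{proof}
By \ref{orbit} (a) we may assume that $f\in\F$. Let $\delta$ be as in \ref{numbers} (b). Choose $m_1\geq m_0(n)$, depending only on $n$, so that for $m\geq m_1$ the integer $\lfloor\delta m\rfloor$ satisfies \eqref{ineq}, and moreover
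\[
\lfloor\delta m\rfloor-3n-6\geq \delta m/2,\qquad e-1\geq m/2 .
\]
Take $k=\lfloor\delta m\rfloor$ if $m\geq m_1$, and $k=3n+7$ if $m_0(n)\leq m<m_1$. In both cases $3n+7\leq k\leq nm$ and \eqref{ineq} holds. Let $c$ and $B$ be as in \ref{count}.

The affine space of the statement is a union of slices. If the constructible set $B$ met it in a dense subset, then $B$ would contain a non-empty open subset of it, and hence a non-empty open subset of some slice. This is excluded by \ref{count}. So there is a non-empty open set $U$ disjoint from $B$.

For $f\in U$, by \ref{count} and \ref{volume}, every model has canonical volume at least
\[
m\left(\frac{c\,(e-1)}{c+e+1}\right)^n>0 .
\]
If $m\geq m_1$, then $c\geq\delta m/(2n+6)$ and $c+e+1\leq2m$, so this number is at least $\bigl(\delta/(8n+24)\bigr)^n m^{n+1}$. Only finitely many values of $m$ remain, and (a) follows.

For (b), let $X\subset\PP^{n+1}$ be the irreducible component through the origin of the projective closure of $\{f=0\}$. It is a model of $V_f$, and its degree $d$ satisfies $m\leq d<(n+1)m$. On its normalization $X^\nu$, the class $(d-n-2)L-K_{X^\nu}$ is that of the conductor, which is effective. Therefore the canonical volume of $X$ is at most $d(d-n-2)^n\leq d^{n+1}$.
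\end{proof}

\begin{cor}\label{conj}
For every $n\geq2$ and every $v>0$, there is an isolated hypersurface singularity of dimension $n$, defined by a polynomial with integer coefficients, such that any algebraic variety containing it is birational to a projective variety of general type with canonical volume greater than $v$.
\end{cor}

\begin{proof}
Apply \ref{main} to $F=x_0^m+\dots+x_n^m$ with $m$ large. Integer points are Zariski dense in an affine space, so $U$ contains one. If a variety contains the corresponding singularity, the projective closure of an affine neighbourhood of the point is a model.
\end{proof}

\begin{rem}
The canonical volume is bounded on any algebraic family of projective varieties. Hence \ref{conj} also gives, in every dimension $n\geq 2$, singularities that occur on no variety birational to a member of a given family, as in \cite{CG}.
\end{rem}

\begin{exam}\label{monoid}
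Some condition on the higher order terms is necessary. If $G$ is a form of degree $m+1$ not divisible by $F$, the projective hypersurface defined by $F+G$ has degree $m+1$ and a point of multiplicity $m$. Projection from this point shows that it is rational. Thus, for every $F$, there are ordinary points with tangent cone $F$ that have rational models.
\end{exam}

\begin{rem}
The values of $m_0(n)$ are those given by the rough estimates in \ref{numbers}, and we do not claim that they are optimal. The proof does not provide equations for the complement of $U$.
\end{rem}

\section{Rational surface singularities whose models are of general type}

The singularities in \ref{main} are not rational, and by \ref{monoid} they have the same resolution graph, when $n=2$, as singularities lying on rational surfaces. In this section we show that a resolution graph alone may force general type, even for rational singularities.

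For $r\geq1$, let $\Gamma_r$ be the weighted dual graph of the following configuration of smooth rational curves with normal crossings. There is a chain $C_1,\dots,C_r$ of curves with self-intersection $-4$, and there are $r$ disjoint configurations $\Delta_1,\dots,\Delta_r$ of $(-2)$-curves of type $\Es_6$. The curve $C_i$ meets one end of the longest chain of $\Delta_i$, at one point, and there are no other intersections. So $C_i\cup\Delta_i$ has the shape of the diagram $\Es_7$:
\begin{equation}\label{E7}
\begin{array}{ccccccccccc}
2&-&3&-&4&-&3&-&2&-&1\\
&&&&|&&&&&&\\
&&&&2&&&&&&
\end{array}
\end{equation}
Here $C_i$ is the rightmost vertex, and the labels are the coefficients of the highest root of $\Es_7$.

\begin{lem}\label{ratgraph}
$\Gamma_r$ is the graph of the minimal resolution of a rational singularity of multiplicity $2r+2$.
\end{lem}

\begin{proof}
Let $\Theta$ be the cycle having the coefficients \eqref{E7} on each $C_i\cup\Delta_i$. Its intersection with the leftmost curve of $\Delta_i$ is $-1$, and with the other curves of $\Delta_i$ it is $0$. Also $\Theta\cdot C_i\leq-4+2+2=0$. As $\Gamma_r$ is connected, it is negative definite, and so it is a resolution graph \cite{Gra}.

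In the root system $\Es_7$ one passes from the sum of the simple roots to the highest root by adding simple roots one at a time, each having intersection number $1$ with the previous cycle. The rightmost vertex is never added, since its coefficient remains $1$. Doing this for each $i$, we pass from the reduced cycle of $\Gamma_r$, which has arithmetic genus $0$, to $\Theta$, always adding a curve that has intersection number $1$ with the previous cycle. Hence $\Theta$ is the fundamental cycle (\cite{Lau} \S4), and $p_a(\Theta)=0$. By \cite{Art66}, the singularity is rational, with multiplicity $-\Theta^2=K\cdot\Theta+2=2r+2$.
\end{proof}

The next lemma follows the known behaviour of rational double points under extremal contractions (cf. \cite{Mor} and \cite{BCO}). We give the short argument that we need.

\begin{lem}\label{E6}
Let $Y$ be a smooth projective surface containing $r\geq2$ disjoint configurations $\Delta_i$ of $(-2)$-curves of type $\Es_6$. Then there is a birational morphism from $Y$ onto a smooth surface with nef canonical class which is an isomorphism near every $\Delta_i$.
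\end{lem}

\begin{proof}
Let $Y\to X$ contract the $\Delta_i$ to rational double points, so that $K_Y$ is the pull-back of $K_X$. We claim that an irreducible curve $\bar G\subset X$ with $K_X\cdot\bar G<0$ and $\bar G^2\leq0$ avoids these points. Let $G\subset Y$ be its strict transform. The intersection numbers of $G$ with the curves of $\Delta_i$ define a vector $\lambda_i$ in the dual of the root lattice $\Es_6$, and
\[
\bar G^2=G^2+\sum_i|\lambda_i|^2 .
\]
Non-zero vectors of this dual lattice have $|\lambda|^2\geq4/3$ (\cite{CS} Chapter 4, \S8). So, if $G$ meets some $\Delta_i$, then $G^2\leq-2$. Together with $K_Y\cdot G<0$, this contradicts the adjunction formula, and the claim is proved.

If $K_X$ is nef, so is $K_Y$, and we are done. Otherwise $X$ has an extremal contraction (\cite{KM} Theorem 3.7). It is not a fibration over a curve, because a component of a fibre through a singular point would contradict the claim. It is not a contraction to a point either. Indeed, in that case $-K_Y$ would be nef and big, whence $p_g(Y)=0$ and $K_Y^2>0$, while Noether's formula gives $K_Y^2=10-8q(Y)-b_2(Y)\leq10-6r<0$. So the contraction is birational, and by the claim it contracts a $(-1)$-curve of $Y$ disjoint from the $\Delta_i$. We blow down this curve and conclude by induction on the Picard number.
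\end{proof}

\begin{teo}\label{rat}
Let $r\geq7$. Every model of a normal surface singularity with resolution graph $\Gamma_r$ is of general type. In particular, there is a rational singularity of multiplicity $16$ that lies only on surfaces of general type.
\end{teo}

\begin{proof}
Let $Y$ be a resolution of a model containing the configuration $\Gamma_r$, and let $Y\to Y_0$ be given by \ref{E6}. The curve $C_i$ meets $\Delta_i$, so it is not contracted. Its image $C_i'$ is a rational curve, and
\begin{equation}\label{KC}
K_{Y_0}\cdot C_i'\leq K_Y\cdot C_i=2 .
\end{equation}
We use the classification of minimal surfaces and of the fibres of elliptic fibrations (\cite{BHPV} Chapters V and VI). The Kodaira dimension of $Y_0$ is non-negative. It is not $0$, since $b_2(Y_0)\geq6r>22$.

Assume that it is $1$. Then $Y_0$ has a relatively minimal elliptic fibration, and $K_{Y_0}$ is numerically a positive multiple of a fibre. Hence each $\Delta_i$ lies in a fibre. This fibre has type $IV^*$, $III^*$ or $II^*$, so it has Euler number at least $8$ and contains no other $\Delta_j$. Writing $\chi=\chi(\OO_{Y_0})$, we obtain $12\chi\geq8r\geq56$, and so $\chi\geq5$.

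The union of the curves $C_i'$ and the configurations $\Delta_i$ is connected and meets several fibres. Thus some $C_i'$ dominates the base, which must then be $\PP^1$. If $m_1,m_2,\dots$ are the multiplicities of the multiple fibres, the canonical bundle formula gives
\[
K_{Y_0}\cdot C_i'\geq\chi-2+\sum_j\Bigl(1-\frac1{m_j}\Bigr)\geq3,
\]
against \eqref{KC}. Therefore $Y$ is of general type. The last assertion follows from \ref{ratgraph} with $r=7$.
\end{proof}

\begin{rem}
The oriented link of a normal surface singularity determines the graph of its minimal good resolution \cite{Neu}. So, for the singularities in \ref{rat}, the topology of the germ is enough to determine the Kodaira dimension of every projective surface on which it lies.
\end{rem}

\end{document}
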